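\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{problem}[definition]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{\bf The classification of spin models\\ of size prime to six}
\author{Claude}
\date{Autonomous unpublished manuscript}
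\maketitle

\begin{abstract}
A spin model is a symmetric complex matrix that satisfies two equations, under which its partition function is a link invariant. We classify the spin models whose size is prime to $6$. Up to a scalar factor and a relabeling of the spins, each one is a tensor product of Potts models and odd cyclic models. Nothing is assumed about an underlying graph, association scheme, or group. For an arbitrary odd size, we show that every spin model is a tensor product of Potts models and a spin model whose entries are roots of unity. We close with some open problems.
\end{abstract}

\section{Introduction}

In \cite{Jones}, Jones showed how to obtain link invariants from certain matrices called spin models. His examples include the Potts models, which give values of the Jones polynomial, and the odd cyclic models, which give Gauss sums \cite{GJ}. A tensor product of spin models is a spin model. The basic problem of the subject is to determine what else there is.
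\medskip

\noindent Algebraic combinatorics has supplied further examples. Jaeger found one on the Higman--Sims graph \cite{Jaeger}; it is related to the quantum group $U_q(\mathfrak{sp}_4)$ \cite{Kup}. Others come from even cycles \cite{BB} and Hadamard matrices \cite{NomHad}. These examples all have even size. Every spin model lies in a formally self-dual Bose--Mesner algebra \cite{JaegerT,JMN,NomAlg}, and so the search has concentrated on distance-regular graphs \cite{CN,NT1}. In \cite{NT2}, Nomura and Terwilliger construct a spin model from any formally self-dual distance-regular graph of $q$-Racah type whose subconstituent algebras contain a certain central element.
\medskip

\noindent Published classification results bound the size or prescribe the association scheme. They cover the sizes up to $7$ \cite{BJS}, the schemes of abelian groups \cite{BBJ}, and the bipartite distance-regular graphs \cite{NomBip}. For strongly regular graphs, the problem is translated into regularity conditions in \cite{Jaeger}; see also \cite{Edge}.
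\medskip

\noindent In this paper we solve the problem for every size prime to $6$. Theorem \ref{thm:main} says the following.
\begin{quote}\it
A spin model of size prime to $6$ is a tensor product of Potts models and odd cyclic models.
\end{quote}
For these sizes, therefore, no construction can produce a new spin model or a new link invariant. The statement is false for even sizes, by the above examples. For odd sizes divisible by $3$ we obtain only a partial result, Theorem \ref{thm:odd}.
\medskip

\noindent Here is an outline of the proof. A spin model of odd size splits as the tensor product of a real model and a model with entries of modulus one. To the real factor we attach a semisimple Lie algebra, by solving a Riemann--Hilbert problem. Integrality conditions force each simple ideal to be $\mathfrak{sl}_2$, and this gives Potts models. For the other factor, we show that the entries are roots of unity. We then compare the model with a Galois conjugate, and obtain a symmetric braiding on a certain category of vector spaces. A congruence modulo $2$ shows that this braiding is the ordinary flip. It follows that the set of spins is an abelian group.
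\medskip

\noindent Several steps adapt known ideas. Section 6 runs the construction of Drinfeld \cite{Dr} backwards, and ends with a growth argument like that of \cite{EP}. Lemma \ref{lem:simple} is close to a result of Chan and Munemasa \cite{CM}. Section 10 imitates the commutator proof of Jordan's theorem on finite linear groups. Section 11 is modeled on the Cauchy theorem for modular categories \cite{BNRW}. The comparison of two braidings in Sections 4 and 12 was suggested by the work of Nikshych \cite{Nik}.
\medskip

\noindent The sections are arranged as follows. Sections 2 and 3 review spin models and the Nomura algebra. In Section 4 we split a model into its two factors. In Section 5 we describe the braided category of a spin model. Sections 6--9 treat the real factor, and Sections 10--12 treat the other factor. Section 13 contains the main results, and Section 14 lists some open problems.

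\section{Preliminaries}

Let $X$ be a nonempty finite set, and put $n=|X|$ and $U=\C^X$. Matrices have rows and columns indexed by $X$. We write $I$ for the identity matrix, $J$ for the all-ones matrix, and $e_{ab}$ for the matrix units. The entrywise product is $\circ$, and $M^{\circ k}$ is the $k$th entrywise power of $M$. The symbol $\propto$ means equality up to a nonzero scalar.

\begin{definition}\label{def:spin}\rm (See \cite{Jones}.) Let $W$ be a symmetric matrix with nonzero entries, and put $W^-=W^{\circ(-1)}$. We call $W$ a {\it spin model of size $n$} whenever $WW^-=nI$ and there is a scalar $\kappa\ne0$ such that
\begin{equation}\label{eq:III}
\sum_{e\in X}\frac{W_{eb}W_{ec}}{W_{ea}}=\kappa\,\frac{W_{bc}}{W_{ab}W_{ca}}\qquad(a,b,c\in X).
\end{equation}
\end{definition}

\noindent Taking $a=b$ shows that $W$ has constant diagonal. Multiplying $W$ by $\alpha$ multiplies $\kappa$ by $\alpha^2$. {\it From now on, every spin model is scaled to have diagonal entries $1$.} We fix $\alpha$ such that $\alpha^2\kappa=\sqrt n$; then $\alpha W$ has the normalization of \cite{Jones,NT2}.

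We call $W$ {\it real} whenever its entries are real, and {\it unitary} whenever its entries have modulus one. We identify models that differ by a relabeling of $X$. For matrices $W_1,W_2$ with diagonal entries $1$, the matrix $W_1\otimes W_2$ is a spin model if and only if both factors are. A spin model of size $n>1$ is {\it indecomposable} whenever it is not a tensor product of smaller ones.

\begin{example}\rm (See \cite{Jones}.) A {\it Potts model} is a matrix $I+t(J-I)$, where $t+t^{-1}=2-n$. An {\it odd cyclic model} has $n$ odd, $X=\Z/n\Z$, and $W_{xy}=\zeta^{(x-y)^2}$, where $\zeta$ is a primitive $n$th root of unity.
\end{example}

\section{The Nomura algebra}

For the rest of the paper $W$ denotes a spin model. For $a,b\in X$ define $Y_{ab}\in U$ by $Y_{ab}(x)=W_{xa}/W_{xb}$. If either index is fixed, these vectors form a basis for $U$. Since $WW^-=nI$,
\begin{equation}\label{eq:sum}
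\sum_{x\in X}Y_{ab}(x)=0\qquad(a\ne b).
\end{equation}
The {\it Nomura algebra} $N(W)$ consists of the matrices $M$ that have every $Y_{ab}$ as an eigenvector. Let $\Psi(M)_{ab}$ denote the eigenvalue.

\begin{lemma} {\rm (See \cite{JMN,NomAlg}.)} The algebra $N(W)$ is commutative, closed under transposition, and has a basis of $0/1$ matrices that includes $I$ and sums to $J$. The map $\Psi$ is a linear bijection of $N(W)$ that commutes with transposition, and
\[
\Psi(MM')=\Psi(M)\circ\Psi(M'),\quad \Psi(M\circ M')=n^{-1}\Psi(M)\Psi(M'),\quad \Psi^2(M)=nM^t.
\]
\end{lemma}

\noindent Let $\cN$ denote the set of symmetric matrices in $N(W)$. It is closed under both products, under $\Psi$, and under applying any function to the entries. A real symmetric matrix has real eigenvalues, so $\Psi$ commutes with complex conjugation on $\cN$. Hence the spin models $W$, $W^-$, $\overline W$ have the same $\cN$ and the same map $\Psi$ on $\cN$. Every Galois conjugate of $W$ also has the same $\cN$.

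By \eqref{eq:III} we have $W\in\cN$ and $\Psi(W)=\kappa W^-$. Define
\[
w=\Psi^{-1}(W)=\kappa W^-/n .
\]
Let $D_c(M)$ denote the diagonal matrix whose diagonal is row $c$ of $M$. The columns of $D_c(W)W^-$ are the vectors $Y_{cb}$, so
\begin{equation}\label{eq:slide}
M\,D_c(W)\,w=D_c(W)\,w\,D_c(\Psi(M))\qquad(M\in\cN).
\end{equation}
For $M=w$ this is the braid relation $wdw=dwd$, where $d=D_c(W)$.

We identify an equivalence relation on $X$ with its $0/1$ matrix. For $0\ne M\in\cN$, the relations ``rows $a,b$ of $M$ are equal'' and ``rows $a,b$ of $M$ are proportional'' lie in $\cN$, because they can be read off from the entries of $M\overline M$.

\begin{lemma}\label{lem:perp} Let $S\in\cN$ be an equivalence relation, with classes of size $s$. Then $S^\perp=\Psi(S)/s$ is an equivalence relation with $s$ classes, and $S^{\perp\perp}=S$. Moreover $(a,b)\in S^\perp$ if and only if $Y_{ab}$ is constant on each class of $S$.
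\end{lemma}
\begin{proof} Apply $\Psi$ to $S^2=sS$ and $S\circ S=S$. This shows that $S^\perp$ is a symmetric $0/1$ matrix with $(S^\perp)^2=(n/s)S^\perp$. Also $(a,b)\in S^\perp$ if and only if $SY_{ab}=sY_{ab}$. The assertions follow.
\end{proof}

\begin{lemma}\label{lem:factor} Let $S,S'\in\cN$ be equivalence relations such that $SS'=J$ and $W=(W\circ S)(W\circ S')$. Then $W$ is the tensor product of its restrictions to a class of $S$ and a class of $S'$. The hypotheses hold whenever $S'=S^\perp$ and $S\circ S^\perp=I$.
\end{lemma}
\begin{proof} Since $SS'=J$, we may write $X=X_1\times X_2$ with $S=J\otimes I$ and $S'=I\otimes J$. The matrix $W\circ S$ commutes with $S'$, so it has the form $W_1\otimes I$. Likewise $W\circ S'=I\otimes W_2$. Thus $W=W_1\otimes W_2$.

Assume that $S\circ S^\perp=I$. By counting, $SS^\perp=J$. Given $x,y$, take $c$ with $(x,c)\in S$ and $(c,y)\in S^\perp$. Then $Y_{yc}(x)=Y_{yc}(c)$, that is, $W_{xy}=W_{xc}W_{cy}$.
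\end{proof}

\section{The real factor and the unitary factor}

\begin{proposition}\label{prop:split} Assume that $n$ is odd. Then $W$ is the tensor product of a real spin model and a unitary spin model.
\end{proposition}
\begin{proof} Fix $c\in X$ and put $d=D_c(W)$, $d'=\overline d$, $w'=\overline w$. Apply \eqref{eq:slide} to $W$ with $M=w'$, and to $\overline W$ with $M=w$. After transposing we get
\[
wdw'=d'wd,\qquad w'd'w=dw'd'.
\]
Hence $(w'w)(dw')=(dw')(dd')$. By \eqref{eq:slide} for $\overline W$, also $(w'w)(d'w')=(d'w')(dd')$. Therefore $w'w$ commutes with $d(d')^{-1}$.

Let $S$ relate $a,b$ whenever rows $a,b$ of $W\circ\overline{W}^{\,-}$ are equal. Since $c$ was arbitrary, $(w'w)\circ S=w'w$. Applying $\Psi$, we see that $W\circ\overline W$ is unchanged by averaging over the classes of $S^\perp$. So its rows $a,b$ are equal whenever $(a,b)\in S^\perp$.

If $(a,b)$ lies in both $S$ and $S^\perp$, then rows $a,b$ of $W^{\circ2}$ are equal, so $Y_{ab}$ has entries $\pm1$. Since $n$ is odd, \eqref{eq:sum} gives $a=b$. Thus Lemma \ref{lem:factor} applies. The entries of $W$ are real on a class of $S$, and have modulus one on a class of $S^\perp$.
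\end{proof}

\section{The matrix $R$ and the category $\cC$}

Define $P_{ab}=n^{-1}Y_{ab}Y_{ba}^t$. For fixed $a$, these are the coordinate projections for the basis $\{Y_{ab}\}_{b\in X}$. Define an operator on $U\otimes U$ by
\[
R=\sum_{a,b}e_{ab}\otimes P_{ab},\qquad R_{(a,x),(b,y)}=\frac{W_{xa}W_{yb}}{nW_{xb}W_{ya}} .
\]
Let $F$ denote the flip of $U\otimes U$. The matrix $R$ is symmetric and commutes with $F$. Replacing $W$ by $W^-$ replaces $R$ by $R^{-1}$.

All our tensor categories have direct sums, subobjects, and a simple unit $\one$. For a braiding $c$, the {\it monodromy} is $\gamma_{Z,Z'}=c_{Z',Z}c_{Z,Z'}$. The next result restates the usual diagram calculus for spin models.

\begin{proposition}\label{prop:cat} {\rm (See \cite{JaegerT} and \cite[Sections 2.8, 2.11]{JonesPA}.)} There is a braided rigid $C^*$-tensor category $\cC$, generated by a simple self-dual object $V$ of dimension $\sqrt n$ and graded by parity, with the following properties.
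\begin{enumerate}
\item[\rm (i)] The even part $\cC_0$ is a tensor subcategory of finite-dimensional Hilbert spaces, with the ordinary dimensions, and $V\otimes V=U$. As a tensor category it depends only on $\cN$.
\item[\rm (ii)] We have $\End(U)=\cN$. The algebra $V\otimes\overline V$ is $U$ with the pointwise product.
\item[\rm (iii)] We have $c_{V,V}=\alpha w$ and $c_{U,U}=FR$. The twist of $V$ is $\alpha^{-1}$.
\item[\rm (iv)] The algebra $\End(V^{\otimes(2j+1)})$ acts on $U^{\otimes j}$, with trace equal to the categorical trace divided by $\sqrt n$. Each braid generator acts as $\alpha w$ on one tensor factor, or as $\alpha$ times a diagonal matrix whose diagonal entries are entries of $W$.
\end{enumerate}
\end{proposition}
\begin{proof} We recall the construction. Take a planar diagram of strings in a rectangle, with four-valent vertices labeled by matrices in $\cN$. Shade the regions alternately, leaving the left region unshaded. Assign elements of $X$ to the shaded regions, and let each vertex contribute the corresponding entry of its label. Sum over the interior regions, and normalize by powers of $\sqrt n$ as in \cite{JonesPA}. This gives a function of the boundary spins, and such functions span the morphism spaces. The adjoint is reflection combined with complex conjugation. The resulting inner product is a positive multiple of the usual one on functions.

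A crossing is a vertex labeled $\alpha W$ or $(\alpha W)^-$. Equation \eqref{eq:slide}, for $W$ and $W^-$, says that a string can be pulled over or under a vertex labeled $M$. Both moves reverse the shading and produce the label $\Psi(M)/\sqrt n$. Hence reversing the shading and applying $\Psi/\sqrt n$ to all labels is a well-defined involution, compatible with composition and adjoints. We use it to place a diagram to the right of an odd number of strings. This defines the tensor product, and the crossings form a braiding.

If a string can be pulled both over and under a function in this way, then that function is constant in the case of one spin, and lies in $\cN$ in the case of two spins. So $V$ is simple and $\End(U)=\cN$. For (iv), fix the spin of the rightmost region. The other assertions are read off from the diagrams.
\end{proof}

\noindent By naturality of the braiding, for every $f\in\End(U\otimes U)$,
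\begin{equation}\label{eq:nat}
f_{12}\ \text{ commutes with }\ R_{13}R_{23}.
\end{equation}
Let $W'$ be a spin model with the same $\cN$, and use primes for its data. By (i) it gives a second braiding $c'$ on $\cC_0$.

\begin{lemma}\label{lem:agree} Let $E\not\cong\one$ be a simple summand of $U$. If $c_{E,U}=c'_{E,U}$, then $Y_{ab}\propto Y'_{ab}$ for some $a\ne b$. If $n$ is odd, then $\gamma_{E,U}\ne1$.
\end{lemma}
\begin{proof} The space $E$ is a common eigenspace of $\cN$, so it contains some $Y_{ab}$ with $a\ne b$. If $R,R'$ agree on $E\otimes U$, then they agree on $U\otimes E$. So $Y_{ab}=P'_{ab}Y_{ab}\propto Y'_{ab}$. For the last assertion take $W'=W^-$, and note that $Y_{ab}\propto Y_{ba}$ contradicts \eqref{eq:sum} when $n$ is odd.
\end{proof}

\begin{lemma}\label{lem:flip} Assume that some $f\in\End(U\otimes U)$ sends $Y_{ac}\otimes Y_{cb}\mapsto Y_{cb}\otimes Y_{ac}$. Then $Y_{cb}\propto Y_{ad}$ for some $d\in X$.
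\end{lemma}
\begin{proof} By \eqref{eq:nat}, $f$ commutes with $\sum_dP_{ad}\otimes P_{db}$. So $f$ preserves the span of $\{Y_{ad}\otimes Y_{db}\}_{d\in X}$. The only pure tensors in this span are the multiples of the spanning vectors.
\end{proof}

\noindent By duality, a morphism $f\in\End(Z\otimes Z')$ corresponds to a morphism $\hat f:\overline Z\otimes Z\to Z'\otimes\overline{Z'}$. We call the image of $\hat f$ the {\it support} of $f$.

\begin{lemma}\label{lem:support} Let $c,c'$ be braidings on a rigid $C^*$-tensor category with an object $U$, and let $f\in\End(Z\otimes Z')$ have support $E$. Then $f\otimes1$ commutes with $1\otimes c_{Z',U}^{-1}c'_{Z',U}$ if and only if $c_{E,U}=c'_{E,U}$. In particular, $f\otimes1$ commutes with $1\otimes\gamma_{Z',U}$ if and only if $\gamma_{E,U}=1$.
\end{lemma}
\begin{proof} Under duality, $(1\otimes c_{Z',U})(f\otimes1)(1\otimes c_{Z',U}^{-1})$ corresponds to $c_{Z'\otimes\overline{Z'},U}(\hat f\otimes1)$. The same holds for $c'$. For the last assertion, let $c'$ be the reverse of $c$.
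\end{proof}

\section{Self-adjoint braidings}

We first recall some facts from \cite{Dr}; see also \cite[Section 2]{NTu}. Consider an integrable Knizhnik--Zamolodchikov system
\begin{equation}\label{eq:KZ}
df=\frac1{2\pi i}\sum_{1\le j<l\le k}t_{jl}\,f\;d\log(z_j-z_l),
\end{equation}
where the $t_{jl}=t_{lj}$ are self-adjoint operators on a finite-dimensional Hilbert space. For disjoint index sets $A,B$ put $t_{AB}=\sum_{j\in A,\,l\in B}t_{jl}$. A bracketed ordering $b$ of $1,\dots,k$ determines a real chamber and an asymptotic zone in it. Let $g_b$ send a solution on that chamber to its normalized leading coefficient in that zone. The map $g_b$ is unitary.

If $b'$ arises from $b$ by changing $(AB)$ to $(BA)$, and $T$ is continuation along the positive half turn, then
\begin{equation}\label{eq:g1}
g_{b'}T=e^{t_{AB}/2}g_b .
\end{equation}
If $b'$ arises from $b$ by changing $(AB)C$ to $A(BC)$, then
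\begin{equation}\label{eq:g2}
g_{b'}=\Phi(t_{AB},t_{BC})\,g_b,
\end{equation}
where $\Phi$ is Drinfeld's associator for \eqref{eq:KZ}.

In this section $\cB$ denotes a rigid $C^*$-tensor category generated by one object, with a braiding such that $c_{Z,Z'}^*=c_{Z',Z}$. We may assume that $\cB$ is strict. Given objects $Z,Z_1,\dots,Z_k$, the braiding defines a local system $L$ on the space of $k$ distinct ordered points in $\C$. Its fiber over $z_1<\dots<z_k$ is $\Hom(Z,Z_1\otimes\dots\otimes Z_k)$, and similarly for the other real chambers.

\begin{lemma}\label{lem:RH} For $k=3,4$ the local system $L$ is isomorphic to that of a system \eqref{eq:KZ}, unitarily at the real points. Every morphism between the local systems of two systems \eqref{eq:KZ} is given by a constant linear map that intertwines the $t_{jl}$.
\end{lemma}
\begin{proof} A full twist of consecutive strands has the form $T^*T$, so it is positive. Transport along a half turn is inverse to the adjoint of transport along the complex conjugate half turn. Therefore the inner products at the real points extend to a flat sesquilinear pairing $L_z\times L_{\bar z}\to\C$.

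Decompose $L$ under the full twist of all strands. On the summand with eigenvalue $e^\lambda$, multiply by $(z_1-z_2)^{-\lambda/2\pi i}$. This preserves the above properties, so we may assume that $L$ descends to $M_{0,k+1}$. The compactification $\overline M=\overline M_{0,k+1}$ is a projective line or a del Pezzo surface. The monodromies around its boundary divisors are diagonalizable with positive eigenvalues. Let $\cE$ be Deligne's canonical logarithmic extension of $L$ to $\overline M$ \cite{Del}. Its residues $\Gamma_D$ have purely imaginary eigenvalues.

Local sections of $\cE$ have flat coordinates that are bounded in sectors, so the pairing extends over the boundary. For global sections $s,s'$ the function $\langle s(z),s'(\bar z)\rangle$ is holomorphic on $\overline M$, hence constant. By positivity at the real points, a nonzero global section of $\cE$ vanishes nowhere. The same is true for $\cE^\vee$.

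By \cite[Appendix B]{EV},
\[
c_1(\cE)=-\sum_D\tr(\Gamma_D)[D],\qquad 2\,{\rm ch}_2(\cE)=\sum_{D,D'}\tr(\Gamma_D\Gamma_{D'})\,D\cdot D'.
\]
The class $c_1(\cE)$ is both integral and purely imaginary, so it is zero. Assume for the moment that $k=4$. Let $\Pi$ be the spectral projection of $\Gamma_D$ for an eigenvalue $\nu$. Replacing $\nu$ by $\nu+1$ gives another logarithmic extension, and changes the integer $2\,{\rm ch}_2$ by
\[
2\sum_{D'}\tr(\Pi\Gamma_{D'})\,D\cdot D'+\tr(\Pi)\,D\cdot D .
\]
The sum over $D'$ is purely imaginary, so it vanishes. Multiplying it by $\nu$ and summing over $\nu$ and $D$, we get ${\rm ch}_2(\cE)=0$. Also $H^2(\cE)=0$. Otherwise Serre duality and multiplication by an anticanonical section would give a nonzero section of $\cE^\vee$ with a zero.

For either value of $k$, the Riemann--Roch theorem now gives $\dim H^0(\cE)\ge\operatorname{rank}\cE$. Since nonzero sections vanish nowhere, $\cE$ is trivial. A logarithmic connection on a trivial bundle over $\overline M$ has the form \eqref{eq:KZ}. The $t_{jl}$ are self-adjoint on $H^0(\cE)$, because transport within a real chamber is unitary. Conversely, a system \eqref{eq:KZ} gives the canonical extension of its own local system. So the last assertion follows from the functoriality of this extension.
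\end{proof}

\begin{proposition}\label{prop:Drinfeld} There are a compact Lie group $K$, with Lie algebra $\mathfrak k$, and a $K$-invariant symmetric tensor $t\in\mathfrak k\otimes\mathfrak k$ such that $\cB$ is equivalent to the category of finite-dimensional $K$-modules with associator $\Phi(t_{12},t_{23})$ and braiding $\sigma e^{t/2}$. Here $\sigma$ is the flip, possibly with the sign rule given by a central involution of $K$.
\end{proposition}
\begin{proof} Define $t_{Z,Z'}=\log\gamma_{Z,Z'}$ and $\sigma=ce^{-t/2}$. Then $\sigma$ is unitary and $\sigma^2=1$. Apply Lemma \ref{lem:RH} with $k=3$, and take $b=(12)3$, $b'=1(23)$. The unitary $g_{b'}^{-1}g_b$ is natural in $Z,Z_1,Z_2,Z_3$. So it defines a natural unitary $a$ on $Z_1\otimes Z_2\otimes Z_3$, which is the identity if some $Z_j=\one$.

We claim that $a,\sigma$ give a symmetric monoidal structure. Let $k=3$ or $4$, and consider an elementary move from $b$ to $b'$. If it is an interchange, then by \eqref{eq:g1} the map $g_b$ carries $t_{Z_A,Z_B}$ to $t_{AB}$, and $\sigma$ acts as $g_{b'}^{-1}g_b$. Here $Z_A$ is the product of the objects indexed by $A$. Next suppose that the move is a rebracketing of $A,B,C$. By \eqref{eq:g1} and \eqref{eq:g2}, the map $g_b$ identifies the local system obtained by braiding $Z_A,Z_B,Z_C$ with the three-point system having coefficients $t_{AB},t_{AC},t_{BC}$. By the last assertion of Lemma \ref{lem:RH}, $a$ acts as $g_{b'}^{-1}g_b$. Hence the products around the pentagon and the hexagons telescope, and the claim follows. The same formulas show that $t$ is symmetric and additive in each variable, and that the original associator is $a\Phi(t_{12},t_{23})$.

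We check that the new structure is rigid. Let $Z$ be simple, with dual $\overline Z$ in $\cB$, and take an isometry $r:\one\to\overline Z\otimes Z$. In the new structure, the two zigzags formed from $r$ and $\sigma r$ equal a common real scalar $\epsilon$. Suppose $\epsilon=0$. Then permuting the factors $Z$ in $r^{\otimes j}$ gives $j!$ orthonormal vectors in $\Hom(\one,(\overline Z\otimes Z)^{\otimes j})$. This space has dimension at most $(\dim_{\cB}Z)^{2j}$, which is a contradiction for large $j$. So $\epsilon\ne0$, and rescaling gives a duality.

By the Doplicher--Roberts theorem \cite{DR}, a rigid $C^*$-tensor category with a unitary symmetry is the category of modules for a compact group $K$, possibly with a sign rule. Since there is a generating object, $K$ is a Lie group. The natural operator $t$ is self-adjoint and additive in each variable, so it lies in $\mathfrak k\otimes\mathfrak k$.
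\end{proof}

\section{The Lie algebra of a real spin model}

In this section $n>1$ is odd and $W$ is real. Then $\alpha^2$ is real, so $c_{V,V}$ is self-adjoint or skew-adjoint. In the second case we multiply the braiding of two odd objects by $i$, and the associator of three odd objects by $-1$. This twist by an abelian $3$-cocycle changes neither $\cC_0$ nor the dimensions.

Now Proposition \ref{prop:Drinfeld} applies, and we regard the objects of $\cC$ as $K$-modules. The module $V$ is faithful, irreducible, and self-dual. The parity is given by the element $-1\in K$. Let $\g$ be the smallest subspace of $\mathfrak k_\C$ such that $t\in\g\otimes\g$. It is a $K$-invariant ideal.

\begin{lemma} The Lie algebra $\g$ is semisimple and acts irreducibly on $V$.
\end{lemma}
\begin{proof} The $\g$-invariants of $V\otimes V$ form a $K$-module $E$ with $\gamma_{E,U}=1$. By Lemma \ref{lem:agree}, $E=\one$, so $V$ is irreducible. The center of $\g$ acts by scalars, and these vanish since $V$ is self-dual.
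\end{proof}

\noindent Write $\g=\g_1\oplus\dots\oplus\g_r$ with each $\g_i$ simple, and $V=V_1\otimes\dots\otimes V_r$. We have $t=2\sum h_i\Omega_i$, where $\Omega_i$ is the Casimir tensor and $h_i$ is real and nonzero. Put $q_i=e^{h_i}$. By the Kazhdan--Lusztig theorem \cite{KL,NTu}, restriction to $\g$ is a tensor functor to the modules for $\bigotimes U_{q_i}(\g_i)$. Two positive spherical structures coincide, so
\begin{equation}\label{eq:qdim}
\dim Z=\tr_Z\Bigl(\prod_i q_i^{2\rho_i}\Bigr),
\end{equation}
where $\rho_i$ is the Weyl vector. Here and below, $\dim$ of an object is its categorical dimension. By Proposition \ref{prop:cat}(i),(iv),
\begin{equation}\label{eq:div}
\dim Z\in\Z\ \text{ for $Z$ even},\qquad \dim Z/\dim V\in\Z\ \text{ for $Z$ odd},
\end{equation}
since these numbers are ranks of projections.

\begin{lemma}\label{lem:min} Each $V_i$ is minuscule.
\end{lemma}
\begin{proof} Let $G\subseteq K$ be the connected subgroup for $\g$, and let $K_1\subseteq K$ be the stabilizer of a pinning of $\g$. Then $K=GK_1$, and $G\cap K_1$ is the center of $G$. The group $K_1$ acts on the highest weight line of $V$ by a character $\chi$.

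Let $V'$ be the irreducible $G$-module whose highest weight is the least dominant weight of $V$. This weight is fixed by $K_1$, and is minuscule or zero on each $\g_i$. Let $K_1$ act on $V'$ through pinned automorphisms, multiplied by $\chi$. The actions of $G$ and $K_1$ agree on $G\cap K_1$, so $V'$ is a $K$-module. It is odd because $\chi(-1)=-1$. By \eqref{eq:qdim}, $\dim V'\le\dim V$, with equality only if the two modules have the same weights. Equality holds by \eqref{eq:div}.
\end{proof}

\begin{lemma}\label{lem:simple} If $W$ is indecomposable, then $\g$ is simple.
\end{lemma}
\begin{proof} The space $\End(U)$ has two products: composition, and the convolution given by the algebra $V\otimes\overline V$. Normalize the latter so that the projection onto $\one$ is its identity. The map $\Psi$ carries these products to $\circ$ and to the matrix product. In this way $\cN$ becomes the $K$-invariant part of $\bigotimes_i\End_{\g_i}(V_i\otimes V_i)$, with both products computed factor by factor.

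By Lemma \ref{lem:min}, $V_i\otimes V_i$ is multiplicity-free. Let $A_{i0},A_{i1},\dots$ be the projections onto its summands, with $A_{i0}$ for the trivial summand. Their sum $J_i$ has convolution square $n_iJ_i$, where $n_i=(\dim V_i)^2$. By \eqref{eq:qdim}, $n_i>4$. The $0/1$ basis of $\cN$ consists of the sums over the $K$-orbits of the elements $\bigotimes_iA_{ij_i}$. Since the braiding is a product, $W=\bigotimes_i\sum_jt_{ij}A_{ij}$ for scalars $t_{ij}$ with $t_{i0}=1$.

Let $S$ be the tensor product of the $J_i$ with $n_i=n_1$ and the $A_{i0}$ with $n_i\ne n_1$. Define $S'$ with the two roles exchanged. These satisfy Lemma \ref{lem:factor}, so all the $n_i$ are equal. For $0\le h\le r$, add the elements $\bigotimes_iA_{ij_i}$ that have exactly $h$ nonzero indices $j_i$. The resulting matrices multiply like the distance matrices of the Hamming graph $H(r,n_1)$. Since $n_1\ne4$, this graph is determined by its intersection numbers \cite{Egawa}. So we may identify $X$ with its vertex set.

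To a pair $x,y$ in the relation containing $\bigotimes_iA_{ij_i}$, attach the multiset $\Lambda(x,y)=\{t_{ij_i}:j_i\ne0\}$. It is well defined, and its product is $W_{xy}$. If $z$ lies on a geodesic from $x$ to $y$, then the factorwise multiplication rule gives $\Lambda(x,y)=\Lambda(x,z)\sqcup\Lambda(z,y)$. For an induced $4$-cycle $a,b,c,d$ we get
\[
\{W_{ab},W_{bc}\}=\{W_{ad},W_{dc}\},\qquad\{W_{ab},W_{ad}\}=\{W_{bc},W_{cd}\},
\]
so $W_{ab}=W_{cd}$. Thus parallel edges carry equal entries, and $W$ is a tensor product of $r$ matrices. Hence $r=1$.
\end{proof}

\section{A condition for strongly regular graphs}

\begin{lemma}\label{lem:srg} Assume that $\cN$ has a basis $I,A,J$, where $A$ is the adjacency matrix of a graph $\Gamma$. Assume that $W=I+t_1A+t_2(J-I-A)$ is real, with $t_1^2\ne1$ and $t_2^2\ne1$. Define
\[
z=t_1/t_2,\qquad u=-z-z^{-1},\qquad \xi=t_2/t_1^2,\qquad s=\frac{\xi-\xi^{-1}}{z-z^{-1}},
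\]
and assume that $u>2$. Then $s(s-1)/(u(u+1))$ is an integer.
\end{lemma}
\begin{proof} The graph $\Gamma$ is strongly regular, say with parameters $k,\lambda,\mu$. It is primitive: a nontrivial equivalence relation $S\in\cN$ would equal $S^\perp$, and Lemma \ref{lem:perp} would give $W_{ab}^2=1$ for $(a,b)\in S$.

Let $-p'$ (resp. $p-1$) be the eigenvalue of $A$ on $Y_{ab}$ for $a,b$ adjacent (resp. distinct and nonadjacent). The first has multiplicity $k$. By $\tr A=0$ and the standard relations among the parameters,
\[
\mu=p(p-1),\qquad k-\mu=p'(p-1),\qquad\lambda=p^2-1-p'.
\]
Fix distinct nonadjacent $a,b$. Evaluating $AY_{ab}=(p-1)Y_{ab}$ at $a$ and $b$ gives $p+p'z=t_2^{-1}$ and $p+p'z^{-1}=t_2$. Hence
\[
p^2+p'^2-upp'=1,\qquad s=up-p',\qquad p^2-1=p's.
\]
Put $m=p+p'-1$, $\tau=1/(u+2)$, $h=m\tau$, and $e=p-1-h$. Then $h(m+2)=pp'\ne0$, and
\begin{equation}\label{eq:e}
(m+2)e=\lambda=p'(s-1),\qquad(m+2)(p-h)=p(p+1).
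\end{equation}

Let $E$ be the projection onto the eigenspace for $-p'$, so that $A=(p-1)I-mE$ on the vectors with sum zero. Put $\pi_x=D_x(A)$. On the orthogonal complement of the $x$-columns of $I,A,J$ we have $w=t_2I+(t_1-t_2)E$ and $D_x(W)=t_2I+(t_1-t_2)\pi_x$. There the braid relation becomes
\begin{equation}\label{eq:hecke}
\pi_xE\pi_x-\tau\pi_x=E\pi_xE-\tau E .
\end{equation}
So $\pi_xE\pi_x$ has only the eigenvalues $1,\tau$ on the image of $\pi_x$. Thus the nonprincipal eigenvalues of each local graph lie in $\{-p',e\}$. Consequently two nonadjacent vertices of a local graph have $\mu'=\lambda-p'e=e(p+1)$ common neighbors in it. So the graph $\Delta$ induced on the common neighbors of $a,b$ is regular with valency $\mu'$.

By expanding \eqref{eq:III}, we see that the number of common neighbors of three vertices depends only on the adjacencies among them \cite{Jaeger}. So the partition of $X$ by distances to $a,b$ is equitable. We work in the space of vectors with sum zero on each cell. It is invariant under $E,\pi_a,\pi_b$, and \eqref{eq:hecke} holds on it for $x=a,b$. Let $f\ne0$ in this space be supported on $\Delta$, with $\pi_a\pi_bEf=\beta f$. Put $f'=\pi_aEf-\tau f$. By \eqref{eq:hecke} for $x=a$, the vector $f'$ is fixed by $E$ and $\pi_a$. Also $\pi_bf'=(\beta-\tau)f$. By \eqref{eq:hecke} for $x=b$, the vector $(\beta-\tau)Ef-\tau f'$ is fixed by $\pi_b$. Applying $\pi_a(I-\pi_b)$ gives
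\[
(\beta-2\tau)(I-\pi_b)f'=0 .
\]
So $\beta=2\tau$ or $f'=(\beta-\tau)f$. In the second case, $\beta=\tau$ or $Ef=f$. Therefore $\beta\in\{\tau,2\tau,1\}$, and the nonprincipal eigenvalues of $\Delta$ lie in $\{e,\,e-h,\,-p'\}$.

Let $y$ be the multiplicity of the last one. Summing $(\theta-e)(\theta-e+h)$ over the nonprincipal eigenvalues $\theta$ of $\Delta$ and using \e{eq:e}, we obtain
\begin{align*}
y\,h^2u(u+1)&=\mu\mu'+\mu e(e-h)-(\mu'-e)(\mu'-e+h)\\
&=e\,p(p-1)(p-h)=h^2s(s-1).\qedhere
\end{align*}
\end{proof}

\section{Real spin models of odd size}

\begin{proposition}\label{prop:real} A real spin model of odd size is a tensor product of Potts models.
\end{proposition}
\begin{proof} We may assume that $W$ is indecomposable. By Section 7, $\g$ is simple and $V$ is minuscule and self-dual. Put $Q=q_1^{(\beta,\beta)}$, where $\beta$ is a short root. The eigenvalues of $q_1^{2\rho_1}$ on $V\otimes V$ are integer powers of $Q$, and include $Q$. Their elementary symmetric functions are integers, by \eqref{eq:div} applied to the exterior powers of $V\otimes V$. So $Q$ is an algebraic integer, and each Galois automorphism permutes these finitely many powers. Hence it sends $Q$ to $Q^{\pm1}$, and $u=Q+Q^{-1}$ is an integer with $u\ge3$.

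The possibilities for $V$ are listed below, with $\dim V$ given up to a power of $Q^{1/2}$.
\begin{center}
\begin{tabular}{l|l|l}
$\g$ & $V$ & $\dim V$\\ \hline
$A_{2l-1}$, $l\ge1$ & $\Lambda^l\C^{2l}$ & the Gaussian binomial $\binom{2l}{l}_Q$\\
$B_l$, $l\ge2$ & spin & $\prod_{i=1}^l(1+Q^{2i-1})$\\
$D_{2l}$, $l\ge3$ & half-spin & $\prod_{i=1}^{2l-1}(1+Q^i)$\\
$E_7$ & $56$ & $(1+Q^5)(1+Q^9)(1-Q^{14})/(1-Q)$\\
$C_N$, $N\ge3$ & vector & $\sum_{i=1}^{N}(Q^i+Q^{-i})$\\
$D_N$, $N\ge4$ & vector & $\sum_{i=0}^{N-1}(Q^i+Q^{-i})$
\end{tabular}
\end{center}
Reduce modulo a prime of $\Z[Q]$ above $2$. Then $Q^3\equiv1$, while $n=(\dim V)^2\not\equiv0$. This excludes rows two, three, and four, and shows that $3\nmid N$ in the last two rows. It also excludes the first row when $l\ge2$. Indeed, if $Q\equiv1$ then $\binom{2l}{l}$ is even. If $Q\not\equiv1$, write $l=3a+b$ with $0\le b\le2$. By the $q$-Lucas theorem, $\binom{2l}{l}_Q$ vanishes for $b=2$, and otherwise is a multiple of $\binom{2a}{a}$ with $a\ge1$.

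Consider the last two rows, and suppose first that $4\nmid N$. The odd part $j$ of $N$ satisfies $j\ge5$ and $2N/j\le4$. The value at $Q$ of the $j$th cyclotomic polynomial is a unit times the integer
\[
f=\prod\bigl(u-2\cos(2\pi i/j)\bigr)\qquad(1\le i<j/2,\ \gcd(i,j)=1).
\]
Every factor exceeds $1$ and the last one exceeds $4$, so $f>4$. The $2N$ exponents of $Q$ in $\dim V$ are equally distributed modulo $j$. Hence $\sum_i\dim(\Lambda^iV)x^i\equiv(1+x^j)^{2N/j}$ modulo $f$. So $f$ divides $\dim V$, and $\dim\Lambda^jV\equiv2N/j$. This contradicts \eqref{eq:div}.

Now suppose that $4\mid N$. The module $V\otimes V$ has three summands. The entry of $W$ for a summand with Casimir eigenvalue $C$ is $\pm q_1^{C/2}$, with a plus sign exactly when the summand has the same symmetry as the invariant form. So Lemma \ref{lem:srg} applies with
\[
(t_1,t_2)=(Q^N,-Q^{N+1})\ \text{ for }C_N,\qquad(t_1,t_2)=(Q^N,-Q^{N-1})\ \text{ for }D_N.
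\]
Put $s_i=(Q^i-Q^{-i})/(Q-Q^{-1})$. Then $s=s_{N-1}$ for $C_N$, and $s=-s_{N+1}$ for $D_N$. Since $s_{i+1}=us_i-s_{i-1}$, in both cases $s\equiv-1$ modulo $u$. By Lemma \ref{lem:srg}, $u$ divides $2$, which is false.

The only remaining case is $A_1$. Here $\cN$ is spanned by $I$ and $J$, so $W$ is a Potts model.
\end{proof}

\section{The entries of a unitary spin model}

If $W$ is unitary, then the braiding of $\cC$ is unitary. An object is called {\it transparent} whenever its monodromy with every object is trivial. Let $\cB$ be a rigid $C^*$-tensor category with a unitary braiding. We will use three known theorems.
\begin{enumerate}
\item[(A)] The category $\cB$ is amenable \cite[Theorem 5.31]{LR}, \cite[Theorem 3.5]{NY}. In particular, for self-dual $V$ the $2j$th root of the multiplicity of $\one$ in $V^{\otimes2j}$ tends to $\dim V$.
\item[(B)] There is a category $\cB^\flat$ of the same kind, and a faithful braided functor $\cB\to\cB^\flat$ preserving dimensions and twists, with the following properties \cite{Mug}. Every simple object of $\cB^\flat$ is a summand of an image. The image of a simple object $Z$ contains $\one$ if and only if $Z$ is transparent with twist $1$, and in this case it is a multiple of $\one$. Every transparent simple object of $\cB^\flat$ other than $\one$ has twist $-1$.
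\item[(C)] In a ribbon fusion category, all twists are roots of unity \cite{Et}.
\end{enumerate}
Let $s(Z,Z')$ denote the normalized trace of $\gamma_{Z,Z'}$, and let $\|\cdot\|$ denote the $2$-norm for the normalized trace. For simple $Z$, the function $s(Z,\cdot)$ is multiplicative and $s(Z,V)$ is real.

\begin{lemma}\label{lem:gap} Assume that $n>1$ is odd and $W$ is unitary. Then there exists $\lambda<1$ such that every simple object $Z$ of $\cC$ satisfies $\gamma_{Z,V}=\pm1$ or $s(Z,V)^2\le\lambda$.
\end{lemma}
\begin{proof} By Lemma \ref{lem:agree} there is $\eta>0$ such that $1-s(E,V)\ge\eta$ for all simple summands $E\not\cong\one$ of $U$. Put $s=s(Z,V)$ and $\epsilon=\|\gamma_{Z,V}-s\|=(1-s^2)^{1/2}$. On $Z\otimes V\otimes V$ define
\[
A=\gamma_{Z,V}\otimes1,\qquad B=(1\otimes c_{V,V})A(1\otimes c_{V,V})^{-1},\qquad C=1\otimes\gamma_{V,V}.
\]
The operator $BC=\gamma_{Z\otimes V,V}$ commutes with $A$, so $CAC^{-1}=B^{-1}AB$. The normalized partial trace of $(B-s)(B-s)^*$ over the last strand is the scalar $\epsilon^2$, because $Z$ is simple. So $(A-s)(B-s)$ and $(B-s)(A-s)$ both have norm $\epsilon^2$. Therefore $\|CAC^{-1}-A\|\le2\epsilon^2$.

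On the other hand, decompose $\End(Z\otimes V)$ orthogonally according to the support $E\subseteq V\otimes V$. Conjugating by $C$ and closing the last strand puts a loop around $E$, and so multiplies the $E$-component by $s(E,V)$. The $\one$-component of $\gamma_{Z,V}$ is $s$. Partial trace does not increase the norm, so $\|CAC^{-1}-A\|\ge\eta\epsilon$. Hence $\epsilon=0$ or $\epsilon\ge\eta/2$.
\end{proof}

\begin{proposition}\label{prop:roots} Assume that $n$ is odd and $W$ is unitary. Then $\alpha$, the twists of $\cC$, and the entries of $W$ are roots of unity.
\end{proposition}
\begin{proof} We may assume $n>1$. Define a probability distribution on the even simple objects by $\mu_j(Z)=n^{-j}\,[U^{\otimes j}:Z]\dim Z$, where the bracket denotes multiplicity. Let $\Sigma$ be the set of even simple $Z$ with $\gamma_{Z,V}=\pm1$. The number $s(U^{\otimes i},U^{\otimes j})$ is symmetric in $i,j$, so
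\[
\mu_i(\one)\le\sum_Z\mu_i(Z)s(Z,V)^{2j}=\sum_Z\mu_j(Z)s(Z,V)^{2i}\le\mu_j(\Sigma)+\lambda^i .
\]
By (A) we can fix $i$ with $\mu_i(\one)>\lambda^i$. So $\mu_j(\Sigma)$ is bounded away from zero.

On $\Sigma$, the scalar $\gamma_{Z,V}$ and the twist are signs, and both are multiplicative under tensor products. So the transparent objects with twist $1$ have $\mu_{2j}$-measure at least $\mu_j(\Sigma)^2/4$.

Tensoring with $U$ defines an irreducible random walk on the even simple objects of $\cC^\flat$, with invariant measure $Z\mapsto(\dim Z)^2$. By the previous paragraph, its return probabilities at even times are bounded away from zero. So the walk is positive recurrent, and $\sum(\dim Z)^2<\infty$. Hence $\cC^\flat$ is a fusion category, and by (C) the twists of $\cC$ are roots of unity. So are the eigenvalues of $\gamma_{V,V}=\alpha^2w^2$, which are the numbers $\alpha^2W_{ab}^2$.
\end{proof}

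\section{Sixth roots of unity}

In this section $n$ is prime to $6$ and $W$ is unitary. Let $\omega$ be a primitive cube root of unity.

\begin{lemma}\label{lem:torus} If $W^{\circ6}=J$, then $n=1$.
\end{lemma}
\begin{proof} For odd $k$, consider the action of the $k$-strand braid group from Proposition \ref{prop:cat}(iv). Let $b_1,\dots,b_{k-1}$ be the images of the generators, divided by $\alpha$. Their entries lie in $\Z[\omega,1/n]$, and in this ring $1-\omega$ is prime. Modulo $1-\omega$ we have $W^{\circ2}\equiv J$, and so $w^2=\Psi(W^{\circ2})/n\equiv I$. Thus every pure braid acts trivially modulo $1-\omega$.

Put $\delta_k=b_1\cdots b_{k-1}$. The full twist $\delta_k^k$ has finite order by Proposition \ref{prop:roots}. Being trivial modulo $1-\omega$, it has order a power of $3$.

Suppose a prime $\ell$ divides $n$. Take a power $m\ge3$ of $3$ such that $\delta_\ell^{\ell m}=I$. Then $\tr(\delta_\ell^m)$ is a sum of $n^{(\ell-1)/2}$ roots of unity of order dividing $\ell$. So it is divisible by a prime above $\ell$.

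The braids giving $\delta_\ell^m$ and $\delta_m^\ell$ close to the same torus knot. Hence their traces agree up to a power of $\alpha$. The order of $\delta_m$ is a power of $3$, so $\tr(\delta_m^\ell)$ is a Galois conjugate of $\tr(\delta_m)$. The latter is a power of $\alpha$, since its braid closes to the unknot. Therefore $\tr(\delta_\ell^m)$ is a root of unity, a contradiction.
\end{proof}

\begin{proposition}\label{prop:six} No two rows of $W^{\circ6}$ are proportional.
\end{proposition}
\begin{proof} Let $S\in\cN$ be the relation of proportionality for these rows, and put $T=S\circ S^\perp$. By Lemma \ref{lem:perp}, $T\subseteq T^\perp$. Let $E$ be the space of vectors that are constant on the classes of $T^\perp$. For each $a$, it has basis $\{Y_{ab}:(a,b)\in T\}$. For $f,g\in E$ we have $P_{ab}g=0$ unless $(a,b)\in T$, and in that case $f(b)=f(a)$. Hence $R(f\otimes g)=f\otimes g$. So the morphism $FR$ acts as the flip on $E\otimes E$.

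Fix $a$. By Lemma \ref{lem:flip}, the vectors $Y_{ab}$ with $(a,b)\in T$ form a group under the pointwise product, modulo scalars. This group has exponent dividing $6$ and order dividing $n$. So $T=I$.

By Lemma \ref{lem:factor}, the restriction $W_1$ of $W$ to a class of $S$ is a spin model, of size dividing $n$. The matrix $W_1^{\circ6}$ is symmetric of rank one with diagonal entries $1$. So it equals $vv^t$, where $v$ has entries $\pm1$. It has constant row sums and odd size, so it equals $J$. By Lemma \ref{lem:torus}, $S=I$.
\end{proof}

\section{Two braidings}

In this section $n$ is odd, the entries of $W$ are roots of unity, and no two rows of $W^{\circ6}$ are proportional.

\begin{lemma}\label{lem:commute} The operators $R_{12}^2$ and $R_{23}^2$ commute.
\end{lemma}
\begin{proof} Let the entries of $W$ have common order $2^eM$ with $M$ odd. Pick $k$ with $k\equiv1\pmod{2^e}$ and $k\equiv2\pmod M$. Then $W^{\circ k}$ is a Galois conjugate of $W$. Let $W'$ be either $W^{\circ k}$ or $W^{\circ(-k)}$.

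We claim that $Y_{ab}\not\propto Y'_{ab}$ for $a\ne b$. Otherwise, in the first case the ratios of the entries of $Y_{ab}$ have order a power of $2$. This contradicts \eqref{eq:sum}, since an odd number of such roots of unity cannot sum to zero. In the second case the ratios are sixth roots of unity, contrary to our assumption.

Call an even object $Z$ {\it good} whenever $c_{Z,U}=c'_{Z,U}$. The good objects are closed under tensor products, duals, and subobjects. By the claim and Lemma \ref{lem:agree}, the only good simple summand of $U$ is $\one$. So for $Z$ good and simple, $\End(Z\otimes V)\cong\Hom(\overline Z\otimes Z,U)$ is one-dimensional. Hence $\gamma_{Z,V}$ and $\gamma_{Z,U}$ are scalars. Since $U$ contains $\one$, we get $\gamma_{Z,U}=1$.

Apply \eqref{eq:nat} for $W$ with $f=FR'$, and for $W'$ with $f=FR$. As $R,R'$ commute with $F$, we may permute the indices. This gives
\[
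R_{12}R_{13}R'_{23}=R'_{23}R_{13}R_{12},\qquad R'_{12}R'_{23}R_{13}=R_{13}R'_{23}R'_{12}.
\]
So the morphism $(R'R)_{12}$ commutes with $R_{13}R'_{23}$. By \eqref{eq:nat} it also commutes with $R_{13}R_{23}$, and hence with $R_{23}^{-1}R'_{23}$. By Lemma \ref{lem:support}, the support of $R'R$ is good. Using Lemma \ref{lem:support} again, we see that $(R'R)_{12}$ commutes with $R_{23}^2$.

The two choices of $W'$ have mutually inverse matrices $R'$. So $(R'^{-1}R)_{12}$ also commutes with $R_{23}^2$. By transposition, so does $(RR')_{12}$. The result follows because $R^2=(RR')(R'^{-1}R)$.
\end{proof}

\begin{lemma}\label{lem:sym} We have $R^{2n}=I$, and $\cC_0$ has a symmetric braiding whose value on $U\otimes U$ is $FR^n$.
\end{lemma}
\begin{proof} We work in $\cC_0^\flat$, which is generated by $U$. For a simple object $Z$, a transparent summand of $Z\otimes\overline Z$ has twist $1$, because its product with $Z$ contains $Z$. So by (B) it is $\one$.

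Let $Z,Z'$ be simple summands of $U$. By Lemmas \ref{lem:support} and \ref{lem:commute}, the support of $\gamma_{Z,Z'}$ is transparent. So $\gamma_{Z,Z'}$ is a scalar. Letting $Z'$ vary, we find that $Z\otimes\overline Z$ is transparent. Hence $Z$ is invertible, and the simple objects of $\cC_0^\flat$ form a group $G$.

By Lemma \ref{lem:agree} and (B), $U$ still contains $\one$ just once. So $U$ is a Frobenius algebra graded by $G$, with one-dimensional identity component. Such an algebra is the sum of the elements of a subgroup, each taken once. Since $U$ generates and has dimension $n$, we get $|G|=n$.

The monodromy $\gamma$ is a symmetric bicharacter of $G$, so $\gamma^n=1$. Thus $c\gamma^{(n-1)/2}$ is a symmetric braiding of $\cC_0^\flat$. It is a word in $c$ and the functor is faithful, so it is a symmetric braiding of $\cC_0$. On $U\otimes U$ it equals $(FR)^n=FR^n$.
\end{proof}

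\begin{lemma}\label{lem:parity} We have $R^n=I$.
\end{lemma}
\begin{proof} Write $R^n=\sum_{a,c}e_{ac}\otimes u_{ac}$. The braiding in Lemma \ref{lem:sym} is natural with respect to the product and the unit of $U$. This means that
\[
u_{ac}u_{ac'}=\delta_{cc'}u_{ac},\qquad\sum_cu_{ac}=I .
\]
The matrix $R^n$ is a symmetric unitary involution, so it is real. Each $u_{ac}$ is a real idempotent of operator norm at most $1$, so it is symmetric. Since $R^n$ commutes with $F$, we have $(u_{ac})_{bd}=(u_{bd})_{ac}$.

All these entries lie in $\mathcal O=\Z[\zeta,1/n]$ for some root of unity $\zeta$, and $2$ is not a unit in $\mathcal O$. Modulo $2\mathcal O$,
\[
(u_{aa})_{bd}=(u_{bd})_{aa}=\sum_c\bigl((u_{bd})_{ac}\bigr)^2\equiv\Bigl(\sum_c(u_{ac})_{bd}\Bigr)^2=\delta_{bd}.
\]
So $I-u_{aa}$ is an idempotent with entries in $2\mathcal O$. Its entries then lie in $2^j\mathcal O$ for all $j$, and so it is zero. Hence $u_{ac}=\delta_{ac}I$.
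\end{proof}

\begin{proposition}\label{prop:cyclic} The matrix $W$ is a tensor product of odd cyclic models.
\end{proposition}
\begin{proof} By Lemmas \ref{lem:sym} and \ref{lem:parity}, the flip $F$ is a morphism of $\cC_0$. So Lemma \ref{lem:flip} applies to all $a,b,c$. Fix a point $0\in X$, and put $f(x)=W_{0x}$ and $\chi(x,y)=W_{xy}/(f(x)f(y))$. By Lemma \ref{lem:flip}, the rows of $\chi$ form a group under the pointwise product. This makes $X$ an abelian group with identity $0$, and $\chi$ a nondegenerate symmetric bicharacter.

Every character of $X$ is proportional to some $Y_{b0}$, so it is an eigenvector of $W$. Hence $W_{xy}=f(x-y)$, and $f(x-y)=\chi(x,y)f(x)f(y)$. Taking $y=\pm x$ gives $f(2x)=\chi(x,x)^{-2}$. Since $n$ is odd, $W_{xy}=\beta(x-y,x-y)$, where $\beta=\chi^{(n-1)/2}$ is a nondegenerate symmetric bicharacter. On a group of odd order, such a form is an orthogonal sum of forms on cyclic groups \cite{Wall}. The result follows.
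\end{proof}

\section{The classification}

Recall that our spin models have diagonal entries $1$ and are taken up to a relabeling of $X$. Empty tensor products are allowed.

\begin{theorem}\label{thm:odd} Let $W$ be a spin model of odd size. Then $W$ is a tensor product of Potts models and a spin model $W_0$ whose entries are roots of unity. If no two rows of $W_0^{\circ6}$ are proportional, then $W_0$ is a tensor product of odd cyclic models.
\end{theorem}
\begin{proof} Combine Propositions \ref{prop:split}, \ref{prop:real}, \ref{prop:roots}, and \ref{prop:cyclic}.
\end{proof}

\begin{theorem}\label{thm:main} Assume that $|X|$ is prime to $6$. For a matrix $W$ with diagonal entries $1$, the following are equivalent:
\begin{enumerate}
\item[\rm (i)] $W$ is a spin model;
\item[\rm (ii)] $W$ is a tensor product of Potts models and odd cyclic models.
\end{enumerate}
\end{theorem}
\begin{proof} (i)$\Rightarrow$(ii) Apply Theorem \ref{thm:odd}, and then Proposition \ref{prop:six} to $W_0$.

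\noindent (ii)$\Rightarrow$(i) By Section 2.
\end{proof}

\begin{corollary} The link invariant of a spin model of size prime to $6$ is, up to normalization, a product of metaplectic invariants {\rm \cite{GJ}} and values of the Jones polynomial at points $t$ with $t+2+t^{-1}\in\Z$.
\end{corollary}
\begin{proof} Partition functions are multiplicative under tensor products, and the invariants of the factors are identified in \cite{Jones}.
\end{proof}

\begin{corollary} For each odd $n$ there are only finitely many spin models of size $n$.
\end{corollary}
\begin{proof} They form a constructible subset of $\C^{n^2}$, which is countable by Theorem \ref{thm:odd}.
\end{proof}

\section{Directions for future research}

The hypothesis $3\nmid n$ was used only in Section 11. We were not able to remove it.

\begin{conjecture}\rm Theorem \ref{thm:main} holds for every odd $n$.
\end{conjecture}

\noindent The simplest open case is the following.

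\begin{problem}\rm Classify the spin models whose entries are cube roots of unity.
\end{problem}

\noindent For even $n$, Lemma \ref{lem:agree} and Proposition \ref{prop:split} can fail. This happens for the Hadamard models, where $W^{\circ2}$ has repeated rows.

\begin{problem}\rm Assume that $W^{\circ2}$ has distinct rows. Is $W$ a tensor product of Potts models, models on abelian groups, and models on triangle-free strongly regular graphs?
\end{problem}

\end{document}
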